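\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{The curvature decay that excludes embedded eigenvalues on Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Laplacian of a Cartan--Hadamard manifold is shown to have no eigenvalues if the sectional curvature is $o(1/(r\log r))$, and to be purely absolutely continuous if it is $O(r^{-1-\delta})$. In dimension two, $o(1/r)$ excludes eigenvalues, as conjectured by Jitomirskaya and Liu. In no dimension does $O(1/r)$ exclude them. We assume no pinching and no bound on derivatives of the curvature, and the results extend to convex ends.
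\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a connected, complete, noncompact Riemannian manifold of dimension $n\ge2$, and let $\Delta$ be its self-adjoint Laplacian on $L^2(M)$. If $M$ is a Cartan--Hadamard manifold whose sectional curvature $K$ tends to zero at infinity, then the spectrum of $-\Delta$ is $[0,\infty)$. It is an old problem to decide how fast $K$ must decay for this spectrum to contain no eigenvalues. We show that the critical exponent is $1$ in every dimension.

We first recall what was known. Early work dealt mostly with surfaces \cite{Karp,D}. In higher dimensions, Donnelly and Garofalo \cite{DG} assumed that the radial curvature is bounded by a small multiple of $r^{-2}$. Kumura \cite{K2} treated ends on which the level sets of $r$ have principal curvatures between $a/r$ and $b/r$, with $(n-1)(b-a)<2\min\{a,1\}$. On a Cartan--Hadamard manifold, this covers radial curvature at least $-c\,r^{-2}$ with $c<2(n+1)/(n-1)^2$. Ito and Skibsted \cite{IS} and Liu \cite{Liu} weakened his hypotheses. Their criteria still require the Laplacian of a distance-like function to be close to a function with controlled derivative, and a bound on $K$ does not directly provide this. For absolute continuity, see Xavier \cite{X} and Kumura \cite{K3}.

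When the radial curvature tends to $-1$, the sharp rate of convergence is $o(1/r)$ \cite{K1}. Jitomirskaya and Liu \cite{JL} constructed asymptotically flat manifolds with embedded eigenvalues and radial curvature $O(1/r)$. They conjectured that radial curvature $o(1/r)$ excludes positive eigenvalues.

To state the results, we use the setting of \cite{K2}. Let $U\subset M$ be open, with smooth, compact, connected boundary. We call $E=M-\overline U$ an \emph{end with radial coordinates} if the outward normal exponential map of $\partial U$ is a diffeomorphism onto $E$. The set $U$ need not be relatively compact. We put $r=\operatorname{dist}(U,\cdot)$ and
\[
 B(t_1,t_2)=\{x\in E\mid t_1<r(x)<t_2\},\qquad S(t)=\{x\in E\mid r(x)=t\}.
\]
Bounds on $K$ refer to all $2$-planes, and asymptotic bounds are uniform on $S(r)$ as $r\to\infty$. Integrals over subsets of $M$ are taken with the Riemannian measure. The norm of a symmetric $2$-tensor is its operator norm.

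\begin{thm}
Let $E$ be an end with radial coordinates. Assume that, for some $a>0$ and $r_0>0$,
\begin{equation}
 \nabla^2 r\ge\frac ar\,(g-dr\otimes dr)\qquad\text{on }B(r_0,\infty).\tag{$*_1$}
\end{equation}
Assume also that either
\begin{equation}
 -\frac{o(1)}{r\log r}\le K\le\frac{C_0}{r^2}\tag{$*_2$}
\end{equation}
for some constant $C_0$, or
\begin{equation}
 n=2\quad\text{and}\quad K=o(1/r).\tag{$*_3$}
\end{equation}
Let $\lambda>0$, and let $u\not\equiv0$ solve $\Delta u+\lambda u=0$ on $B(r_0,\infty)$. Then
\begin{equation}
 \lim_{R\to\infty}R^{\gamma-1}\int_{B(R,2R)}|u|^2=\infty\qquad\text{for every }\gamma>0.\tag{1}
\end{equation}
\end{thm}

\begin{thm}
If $M$ has an end as in Theorem $1.1$, then $\sigma(-\Delta)=[0,\infty)$ and $-\Delta$ has no eigenvalues.
\end{thm}

A slightly faster decay gives Rellich's theorem with the Euclidean exponent, and also the limiting absorption principle.

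\begin{thm}
Let $E$ be an end with radial coordinates which satisfies $(*_1)$ and, for some $\delta>0$,
\begin{equation}
 -C_0\,r^{-1-\delta}\le K\le C_0\,r^{-2}\qquad\text{on }B(r_0,\infty).\tag{$*_4$}
\end{equation}
\begin{enumerate}[\rm(i)]
\item Every $u$ as in Theorem $1.1$ satisfies $\liminf_{R\to\infty}R^{-1}\int_{B(R,2R)}|u|^2>0$.
\item Suppose that $\overline U$ is compact. Then, for every $\ell>1/2$ and every compact interval $I\subset(0,\infty)$,
\begin{equation}
 \sup_{\lambda\in I,\ 0<|\varepsilon|\le1}
 \bigl\|(1+r)^{-\ell}(-\Delta-\lambda-i\varepsilon)^{-1}(1+r)^{-\ell}\bigr\|<\infty,\tag{2}
\end{equation}
and the spectrum of $-\Delta$ is purely absolutely continuous.
\end{enumerate}
\end{thm}

On a Cartan--Hadamard manifold, take $U$ to be a unit ball. The Hessian comparison theorem gives $(*_1)$ with $a=1/2$ and $r_0=1$. Hence we obtain the following.

\begin{thm}
Let $M$ be an $n$-dimensional Cartan--Hadamard manifold.
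\begin{enumerate}[\rm(i)]
\item If $K=o(1/(r\log r))$, or if $n=2$ and $K=o(1/r)$, then $\sigma(-\Delta)=[0,\infty)$ and $-\Delta$ has no eigenvalues.
\item If $K=O(r^{-1-\delta})$ for some $\delta>0$, then the spectrum is purely absolutely continuous.
\end{enumerate}
\end{thm}

The sign condition on $K$ does not allow a smaller exponent.

\begin{thm}
For every $n\ge2$ and $\lambda>0$, there is an $n$-dimensional Cartan--Hadamard manifold with $-C/(1+r)\le K<0$ on which $\lambda$ is an eigenvalue of $-\Delta$.
\end{thm}

Thus the conjecture of \cite{JL} holds for all surfaces satisfying $(*_1)$. For $n\ge3$ we do not prove it as stated: we lose a factor $\log r$, and we use all sectional curvatures rather than only the radial ones.

We use weighted energy identities in the tradition of Kato \cite{Kato} and Froese and Herbst \cite{FH}, as do \cite{K2,IS}. The obstacle is that $\Delta r$ may oscillate by almost $r^{-1/2}$ over unit distances, whereas these identities tolerate only errors of order $1/r$. We overcome it in two ways. Under $(*_2)$, we regularize $r$ at all dyadic scales by a smoothed inf-convolution. A step of length $t$ averages over a width $\sqrt t$, and the Brascamp--Lieb inequality shows that the convexity lost to negative curvature is bounded independently of $t$. Under $(*_3)$, we keep $r$, and instead average $\partial/\partial r$ over conjugations by imaginary powers of the tangential derivative.

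From now on we assume $a\le1$ and $\delta\le1/2$, which is no restriction.

\section{The second fundamental form and the choice of scales}

\begin{lem}
Assume $(*_1)$. Let $R>8r_0$ and $\kappa>0$, and suppose that $K\ge-\kappa^2$ on $B(R/8,\infty)$. Then $|\nabla^2r|\le\kappa+8/R$ on $B(R/4,\infty)$.
\end{lem}

\begin{proof}
The principal curvatures of $S(r)$ are positive by $(*_1)$. By Riccati comparison, they are at most $\kappa\coth(\kappa(r-R/8))\le\kappa+(r-R/8)^{-1}$.
\end{proof}

To each large $R$ we attach a small number $\omega$ and two lengths $L$ and $T$. Under $(*_2)$, we put
\[
 \omega=\frac1{\log R}+4R\log R\sup_{B(R/8,\infty)}|K|,\qquad
 L=\Bigl(\frac{R\log R}{\omega}\Bigr)^{1/2},\qquad T=\frac L{\log R}.
\]
Under the stronger assumption $(*_4)$, we put instead
\[
 \omega=R^{-\delta/4},\qquad L=R^{1/2+\delta/4},\qquad T=R^{1/2}.
\]
In both cases $\omega\to0$, $T\to\infty$ and $L/R\to0$ as $R\to\infty$. For large $R$ we have
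\begin{equation}
 \frac TL\le\omega,\qquad \frac{\log L}{L^2}\le\frac1{LT}\le\frac\omega R.\tag{3}
\end{equation}
Also $|K|\le(2L)^{-2}$ on $B(R/8,\infty)$. So $|\nabla^2r|\le1/L$ on $B(R/4,\infty)$, by Lemma 2.1.

\section{Regularization of the distance function}

The following proposition is the main geometric step.

\begin{prop}
Assume $(*_1)$ and $(*_2)$. There are smooth functions $s$ and $G$ on some $B(r_1,\infty)$, and a function $\eta=\eta(s)\ge1/s$ tending to $0$ at infinity, such that
\begin{gather}
 |s/r-1|+|\nabla s-\nabla r|+|\nabla^2s|+|G|+|\nabla G|\le\eta,\tag{4}\\
 \nabla^2s\ge\frac as\,(g-ds\otimes ds)-\frac\eta s\,g,\tag{5}\\
 |\Delta s-G|+|\Delta G|\le\frac\eta s.\tag{6}
\end{gather}
Under $(*_4)$, we can take $\eta=O(s^{-\delta/4})$.
\end{prop}

We first describe a single step. For $t\ge1$ and $0\le d<t$, put
\[
 Z=(1-d^2/t^2)^{-1},\qquad c=c(d)=t(Z-1).
\]
Extended by zero to $d\ge t$, the function $e^{-c}$ is a smooth function of $d^2$. For a smooth real function $f$, define
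\[
 (\mathcal S_tf)(x)=-\log\Bigl(t^{-n}\int_{T_xM}e^{-c(|y|)-f(\exp_xy)}\,dy\Bigr),
\]
where $dy$ is the Riemannian measure of $\exp_x^*g$. We pull back functions and tensors by $\exp_x$ without changing notation. Let $\Ex$ be the expectation for the probability measure proportional to $e^{-c-f}dy$. We write
\[
 (Pw)(x)=\Ex[w],\qquad \hat w=w-\Ex[w].
\]
The linear operator $P$ depends on $t$ and $f$. For a unit vector $\xi\in T_xM$, let $V$ be the vector field obtained by parallel transport of $\xi$ along the geodesics from $x$.

The operator $\mathcal S_t$ is a smoothed form of inf-convolution, which preserves convexity on Cartan--Hadamard manifolds \cite{AF}. The proof of (iv) below adapts the proof of Pr\'ekopa's theorem given by Brascamp and Lieb \cite{BL}.

\begin{lem}
There are constants $\varepsilon_n,C>0$, depending only on $n$, with the following property. Let $1\le t\le\varepsilon_nL$. Suppose that
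\[
 |K|\le L^{-2},\qquad|\nabla f|\le2,\qquad|\nabla^2f|\le2/L
\]
on the ball of radius $2t$ about $x$. Let $\|\cdot\|$ be the supremum norm on this ball, and put $\tilde f=\mathcal S_tf$. Then, for every unit vector $\xi$ and every smooth real $w$, the following hold at $x$.
\begin{enumerate}[\rm(i)]
\item $|\tilde f-f|\le Ct$, $\ |\nabla\tilde f-\nabla f|\le Ct/L$, and
\[
 \bigl|\nabla^2\tilde f(\xi,\xi)-\Ex[\nabla^2f(V,V)]\bigr|\le CtL^{-2}.
\]
\item $|\nabla Pw|\le(1+Ct/L)\|\nabla w\|$ and $|\nabla^2Pw|\le\|\nabla^2w\|+C\sqrt t\,L^{-1}\|\nabla w\|$.
\item $\sqrt t\,|\nabla Pw|+t\,|\nabla^2Pw|\le C\|w\|$.
\item Let $0\le m\le1/L$. Suppose that $K\le m^2$ and $\nabla^2f\ge Q$ on the ball, where $Q$ is a symmetric tensor with $|Q|\le m$. Then
\[
 \nabla^2\tilde f(\xi,\xi)\ge\Ex[Q(V,V)]-C(L^{-2}+tm^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We work in the ball of radius $2t$ in $T_xM$ with the metric $\exp_x^*g$, and identify $x$ with its center. For $x'$ near $x$, the exponential map at $x'$ embeds the ball of radius $3t/2$. Put $d(x',y)=|\exp_{x'}^{-1}y|$. The integrals defining $\tilde f(x')$ and $Pw(x')$ then become integrals against $e^{-c(d(x',y))-f(y)}dy$ over our fixed ball. In particular, $\tilde f$ and $Pw$ are smooth. No bound on the injectivity radius of $M$ is needed.

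Write $c=\psi(p)$ with $p=d^2/2$. Then
\begin{equation}
 \psi'=2Z^2/t,\qquad\psi''=8Z^3/t^3.\tag{7}
\end{equation}

\emph{Step 1: the measure.} The measure $dy$ is comparable to Lebesgue measure, $|f(y)-f(x)|\le2d$, and $c\le t/3$ for $d\le t/2$. Hence
\[
 C^{-1}e^{-4t/3}\le t^{-n}\int e^{-c-f(y)+f(x)}\,dy\le Ce^{2t}.
\]
This gives $|\tilde f-f|\le Ct$. Where $Z\ge11$, we have $c\ge5t+(Z-1)/2$. So the lower bound also gives $\Ex[Z^3]\le C$.

Put $A=\nabla_y^2(c+f)+\Ric$. For small $\varepsilon_n$ we have $\nabla_y^2p\ge\frac34g$, and therefore $A\ge g/t$ by (7). We use the Brascamp--Lieb inequality in the following form \cite{KM}. On a compact connected manifold with convex boundary, let $e^{-\Psi}dy$ be a probability measure with $A=\nabla^2\Psi+\Ric>0$. Then
\begin{equation}
 \Ex[\hat\varphi^2]\le\Ex[A^{-1}(d\varphi,d\varphi)].\tag{8}
\end{equation}
Apply this on $\{d\le t'\}$ and let $t'\uparrow t$. We obtain (8) for our measure whenever $\varphi$ and $d\varphi$ grow at most like a power of $Z$. Applying (8) to $\varphi$ and then to $\hat\varphi^2$ gives
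\begin{equation}
 \Ex[\hat\varphi^2]\le t\sup|\nabla\varphi|^2,\qquad
 \Ex[\hat\varphi^4]\le5t^2\sup|\nabla\varphi|^4.\tag{9}
\end{equation}

\emph{Step 2: differentiation formulas.} Let $X$ be a smooth vector field. Put $x_\tau=\exp_x(\tau\xi)$ and $y_\tau=\exp_y(\tau X(y))$. By the Jacobi equation, the logarithm of the Jacobian of $y\mapsto y_\tau$ is
\[
 \tau\dv X-\tfrac12\tau^2\bigl\{\operatorname{tr}((\nabla X)^2)+\Ric(X,X)\bigr\}+O(\tau^3).
\]
For $W\in T_yM$, let $H_c(W)$ and $H_p(W)$ be the Hessians of $c$ and $p$ on the product manifold, evaluated twice on $(\xi,W)$. Put
\begin{align*}
 \beta&=dc(\xi,X)+Xf-\dv X,\\
 \alpha&=H_c(X)+\nabla^2f(X,X)+\operatorname{tr}((\nabla X)^2)+\Ric(X,X).
\end{align*}
In the integrals at $x_\tau$, substitute $y_\tau$ for $y$ and differentiate at $\tau=0$. This gives
\begin{gather}
 \xi\tilde f=\Ex[\beta],\qquad\nabla^2\tilde f(\xi,\xi)=\Ex[\alpha]-\Ex[\hat\beta^2],\tag{10}\\
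 \begin{aligned}
 \xi(Pw)&=\Ex[Xw-\hat\beta\hat w],\\
 \nabla^2Pw(\xi,\xi)&=\Ex\bigl[\nabla^2w(X,X)-2\hat\beta\,Xw+(\hat\beta^2-\alpha)\hat w\bigr].
 \end{aligned}\tag{11}
\end{gather}
We shall use both $X=V$ and $X=0$.

Let $\sigma:[0,1]\to M$ be the radial geodesic from $x$ to $y$. Let $J$ be the Jacobi field along it with end values $\xi$ and $W$. Then $|J|\le C(1+|W|)$, and the second variation formula gives
\[
 H_p(W)=\int_0^1\bigl\{|J'|^2-\langle \mathrm{Rm}(J,\dot\sigma)\dot\sigma,J\rangle\bigr\}.
\]
Since $\int_0^1|J'|^2\ge|W-V|^2$, an upper bound $K\le m^2$ implies
\begin{equation}
 H_p(W)\ge|W-V|^2-Cm^2t^2(1+|W|^2).\tag{12}
\end{equation}
We also have
\begin{equation}
 dp(\xi,V)=0,\qquad|H_p(V)|\le Ct^2L^{-2},\qquad|\nabla V|\le CtL^{-2}.\tag{13}
\end{equation}
The first assertion is the first variation formula. The second follows from (12) with $m=1/L$ and from the index lemma applied to the parallel field. For the third, $\nabla_WV$ is the integral along $\sigma$ of the parallel transports of $\mathrm{Rm}(\dot\sigma,J_0)V$, where $J_0$ is the Jacobi field with end values $0$ and $W$.

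\emph{Step 3: proof of {\rm(i)} and {\rm(ii)}.} Take $X=V$. By (7) and (13),
\[
 \beta=Vf-\dv V,\qquad|\alpha-\nabla^2f(V,V)|\le CtL^{-2}Z^2.
\]
Moreover, $|\nabla(Vf)|\le C/L$ and $|\dv V|\le CtL^{-2}$. Applying (9) to $Vf$, we obtain
\[
 \Ex[\hat\beta^4]^{1/4}\le C\sqrt t/L.
\]
Since $|Vf(y)-\xi f(x)|\le2t/L$, assertion (i) follows from (10).

By (9), $\Ex[\hat w^2]^{1/2}\le\sqrt t\,\|\nabla w\|$. The argument of Step 1 also gives $\Ex[Z^4]\le C$, so $\Ex[\alpha^2]^{1/2}\le C/L$. Now (ii) follows from (11) and the Schwarz inequality.

\emph{Step 4: proof of {\rm(iii)}.} Take $X=0$. Then $\beta=dc(\xi,0)$ and $\alpha=H_c(0)$, and (7) gives $|\alpha|\le CZ^3/t$. By (10) and (i),
\[
 \Ex[\hat\beta^2]=\Ex[\alpha]-\nabla^2\tilde f(\xi,\xi)\le C/t.
\]
Hence (iii) follows from (11).

\emph{Step 5: proof of {\rm(iv)}.} Keep $X=0$, and apply (8) to $\beta$ in (10). Since
\[
 H_c(W)=\alpha+2\,d\beta(W)+\nabla_y^2c(W,W),
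\]
we get
\[
 \nabla^2\tilde f(\xi,\xi)\ge\Ex\bigl[\alpha-A^{-1}(d\beta,d\beta)\bigr]
 =\Ex\Bigl[\min_W\bigl\{H_c(W)+(\nabla^2f+\Ric)(W,W)\bigr\}\Bigr].
\]
Write $W=V+z$. By (7), (12) and $mt\le\varepsilon_n$,
\[
 H_c(W)\ge\psi'H_p(W)\ge|z|^2/t-Ctm^2Z^2.
\]
Put $m_1=m+nL^{-2}$. Then
\[
 (\nabla^2f+\Ric)(W,W)\ge Q(V,V)-nL^{-2}-2m_1|z|-m_1|z|^2.
\]
As $m_1t\le1/2$, the terms containing $z$ add up to at least $-2tm_1^2\ge-C(tm^2+L^{-2})$. Taking expectations proves (iv).
\end{proof}

\begin{proof}[Proof of Proposition $3.1$]
Fix a large $R$, and let $\omega,L,T$ be as in Section 2. The constants below do not depend on $R$. Put $t_j=2^{-j}T$ for $0\le j\le N$, where $1\le t_N<2$. Thus $N+1\le C\log L$. Define
\[
 f_0=r,\qquad f_{j+1}=\mathcal S_{t_j}f_j,\qquad s_R=f_{N+1}.
\]
Let $P_j$ be the operator $P$ belonging to $t_j$ and $f_j$. We begin on $B(R/4,4R)$, and at step $j$ we remove a collar of width $2t_j$ from each side. Since $\sum t_j\le2T$, the final domain contains $B(R/2,2R)$. Each function is estimated on its own domain.

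By Lemma 3.1(i) and induction,
\[
 |f_j-r|\le CT,\qquad|\nabla f_j-\nabla r|\le CT/L,\qquad|\nabla^2f_j|\le L^{-1}+CTL^{-2}.
\]
As $T/L\le\omega\to0$, the lemma does apply at every step.

Put $Q=\frac ar(g-dr\otimes dr)$. Then $|Q|\le C/R$ and $|\nabla Q|\le C/(RL)$. Suppose that $\nabla^2f_j\ge Q-\epsilon_jg$ with $0\le\epsilon_j\le1/R$. By $(*_1)$, this holds for $j=0$ with $\epsilon_0=0$. Lemma 3.1(iv), applied to $Q-\epsilon_jg$ with $m=C/R$, gives the same inequality for $f_{j+1}$ with
\[
 \epsilon_{j+1}=\epsilon_j+C\Bigl(\frac1{L^2}+\frac{t_j}{RL}\Bigr).
\]
By (3), these increments add up to at most $C\omega/R<1/R$. So the induction continues to the last step, and
\[
 \nabla^2s_R\ge Q-\frac{C\omega}R\,g.
\]

Next we study $\Delta s_R$. Taking the trace in Lemma 3.1(i) gives
\[
 \Delta f_{j+1}=P_j\Delta f_j+e_{j+1},\qquad\|e_{j+1}\|\le Ct_jL^{-2}.
\]
Put $e_0=\Delta r$, so that $\|e_0\|\le C/L$. Then
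\[
 \Delta s_R=G_R+e_{N+1},\qquad G_R=\sum_{j=0}^NP_N\cdots P_je_j.
\]
In the $j$-th term, use Lemma 3.1(iii) for $P_j$ and Lemma 3.1(ii) for the later factors. Since $\prod_i(1+Ct_i/L)\le C$, every $P_i\cdots P_je_j$ has gradient at most $C\|e_j\|/\sqrt{t_j}$. It follows that
\[
 \|\nabla^2P_N\cdots P_je_j\|\le\frac{C\|e_j\|}{t_j}+C\sum_{i>j}\frac{\sqrt{t_i}}L\,\frac{\|e_j\|}{\sqrt{t_j}}\le\frac{C\|e_j\|}{t_j}.
\]
Summing over $j$ and using (3), we find
\[
 |G_R|+|\nabla G_R|\le\frac CL\le C\omega,\qquad
 |\nabla^2G_R|+|e_{N+1}|\le\frac C{LT}+\frac{C(N+1)}{L^2}\le\frac{C\omega}R.
\]

Finally, let $R$ run through the large powers of $2$. Choose a partition of unity $\chi_R=\chi(r/R)$ near infinity, with $\chi_R\ge0$ supported in $B(R/2,2R)$. Then $|\nabla\chi_R|\le C/R$ and $|\nabla^2\chi_R|\le C/(RL)$. Put
\[
 s=\sum_R\chi_Rs_R=r+\sum_R\chi_R(s_R-r),\qquad G=\sum_R\chi_RG_R.
\]
Each term of $\nabla^2s-\sum\chi_R\nabla^2s_R$ is bounded by
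\[
 2|\nabla\chi_R|\,|\nabla(s_R-r)|+|\nabla^2\chi_R|\,|s_R-r|\le\frac{CT}{RL}\le\frac{C\omega}R.
\]
The terms of $\Delta G$ containing derivatives of $\chi_R$ are also at most $C\omega/R$. So is the error made by replacing $r$ with $s$ in $Q$. This proves (4)--(6), with $\eta(s)$ a constant multiple of $\sup_{R\ge s/4}\omega(R)$.
\end{proof}

\section{Analytic propositions}

In this section we assume $(*_1)$ and $(*_2)$, and take $s,G,\eta$ from Proposition 3.1. As in \cite{IS}, we differentiate only the regular part of $\Delta s$.

Let $I\subset(0,\infty)$ be a compact interval and $\lambda\in I$. Let $\Theta>0$ and $\rho$ be smooth functions of $s\ge1$, and put $\mu=s\Theta'/\Theta$. We consider the conditions
\begin{gather}
 0<\mu\le a,\qquad s|\mu'|\le\mu,\tag{14}\\
 \rho'\ge0,\qquad s|\rho''|\le3\rho',\qquad-4s\rho'\rho''\le\mu(\lambda+\rho'^2).\tag{15}
\end{gather}

\begin{prop}
There are $\varepsilon_0,C>0$, depending only on $n$ and $I$, with the following property. Assume $(14)$ and $(15)$, and let $s_0$ be a large number such that $\eta\le\varepsilon_0\mu$ for $s\ge s_0$. Let $w$ be smooth, with compact support in $\{s\ge s_0\}$. Put $v=e^\rho w$ and $\Phi=e^\rho(\Delta+\lambda)w$. Then
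\begin{equation}
 \int\Theta'\,(|\nabla v|^2+|v|^2)\le C\int\Theta\,|\Phi|\,(|\nabla v|+|v|).\tag{16}
\end{equation}
\end{prop}

\begin{proof}
Write $\partial_s=\langle\nabla s,\nabla\,\cdot\,\rangle$ and $q=\lambda+\rho'^2|\nabla s|^2$. Then
\[
 \Phi=\Delta v+qv-\mathcal Bv,\qquad\mathcal Bv=2\rho'\partial_sv+(\Delta\rho)v.
\]
We shall bound all error terms by a multiple of
\[
 \mathcal R=\int\frac{\eta\,\Theta}s\,(|\nabla v|^2+q|v|^2).
\]
Here we use $1+\rho'^2\le Cq$, $|\Theta''|\le2\Theta/s^2$ and $\eta\ge1/s$.

Put $X=\Theta\nabla s$, $b=\Theta G+\Theta'$ and $Yv=2\partial_sv+(G+\mu/s)v$. Thus $\Theta Yv=2Xv+bv$. Integration by parts gives
\begin{align*}
 -\re\int\Theta\,\Phi\,\overline{Yv}
 ={}&\int\bigl\{2(\Theta\nabla^2s+\Theta'ds\otimes ds)(\nabla v,\nabla\bar v)+(Xq)|v|^2\bigr\}\\
 &+\int(b-\dv X)(|\nabla v|^2-q|v|^2)\\
 &+\re\int\bar v\,\langle\nabla b,\nabla v\rangle+\re\int\Theta\,\mathcal Bv\,\overline{Yv}.
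\end{align*}
We estimate the four integrals in turn.

By (4), $g-ds\otimes ds\ge-C\eta g$. Together with (5) and $\mu\le a$, this gives
\[
 \Theta\nabla^2s+\Theta'ds\otimes ds\ge(\Theta'-C\eta\Theta/s)\,g.
\]
Similarly, by (4), (5) and (15),
\[
 Xq=2\Theta\bigl\{\rho'\rho''|\nabla s|^4+\rho'^2\nabla^2s(\nabla s,\nabla s)\bigr\}\ge-(\Theta'+C\eta\Theta/s)\,q.
\]
The second integral is $O(\mathcal R)$, because
\[
 b-\dv X=\Theta(G-\Delta s)+\Theta'(1-|\nabla s|^2)=O(\eta\Theta/s).
\]
The third equals $-\frac12\int\Delta(\Theta G)|v|^2+\re\int\Theta''\bar v\,\partial_sv$. This is $O(\mathcal R)$ by (4) and (6). For the fourth, write $\mathcal Bv=\rho'(Yv+\zeta v)$, where $|\zeta|\le C/s$ by (6) and (15). Then $\re(\mathcal Bv\,\overline{Yv})\ge-C\rho's^{-2}|v|^2$. Altogether,
\begin{equation}
 \int\Theta'(2|\nabla v|^2-q|v|^2)\le\int\Theta|\Phi||Yv|+C\mathcal R.\tag{17}
\end{equation}

Next, multiply the formula for $\Phi$ by $\Theta'\bar v$ and integrate. Since $\re(\bar v\,\mathcal Bv)=\dv(|v|^2\nabla\rho)$, we obtain
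\begin{equation}
 \int\Theta'(q|v|^2-|\nabla v|^2)\le\int\Theta'|\Phi||v|+C\mathcal R.\tag{18}
\end{equation}
Add $3/2$ times (18) to (17). The left side becomes $\frac12\int\Theta'(|\nabla v|^2+q|v|^2)$. Since $\eta\Theta/s\le\varepsilon_0\Theta'$, it absorbs $C\mathcal R$ when $\varepsilon_0$ is small. Finally, $|Yv|\le C(|\nabla v|+|v|)$.
\end{proof}

Taking $\Theta=s^\gamma$ and using the Schwarz inequality, we obtain a Carleman estimate.

\begin{prop}
Let $0<\gamma\le a$ and $\lambda>0$. There are $s_0$ and $C$ such that
\begin{equation}
 \int s^{\gamma-1}e^{2\rho}|w|^2\le C\int s^{\gamma+1}e^{2\rho}|(\Delta+\lambda)w|^2\tag{19}
\end{equation}
for every $\rho$ satisfying $(15)$ with $\mu=\gamma$, and every smooth $w$ with compact support in $\{s\ge s_0\}$.
\end{prop}

\section{The case of surfaces}

\begin{prop}
Under $(*_1)$ and $(*_3)$, the conclusion of Proposition $4.2$ holds with $s=r$.
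\end{prop}

On the end we have $g=dr^2+F(r,\theta)^2d\theta^2$, with $\theta\in\mathbb R/2\pi\mathbb Z$. A prime now denotes $\partial/\partial r$. Put $h=\Delta r=F'/F$. Then $h\ge a/r$ and $h'+h^2=-K$. By Lemma 2.1,
\[
 h^2+|h'|=o(1/r).
\]
In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(d\theta)$. Consider the self-adjoint operator $D=D(r)=-iF^{-1/2}\partial_\theta F^{-1/2}$. It satisfies
\[
 F^{1/2}\Delta F^{-1/2}=\partial_r^2-D^2-W,\qquad W=\frac{h'}2+\frac{h^2}4,\qquad D'=-\frac12(hD+Dh).
\]
The operator $(D^2)'$ need not be nonpositive. The next lemma corrects this by a small change of the radial derivative.

\begin{lem}
There is a $C^1$ family of bounded skew-adjoint operators $\Gamma(r)$ with
\begin{equation}
 \|\Gamma\|^2+\|\Gamma'\|=o(1/r)\tag{20}
\end{equation}
such that, for every smooth $v(r,\theta)$ and $r>r_0$,
\begin{equation}
 \frac d{dr}\|Dv\|^2\le2\re\langle D^2v,v'+\Gamma v\rangle-\frac{2a}r\|Dv\|^2.\tag{21}
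\end{equation}
\end{lem}

\begin{proof}
We use a special case of a theorem of Axelsson, Keith and McIntosh \cite[Theorem 7.1 and Section 6]{AKM}. Let $D_\beta=-ie^{-\beta}\partial_\theta$, with $\beta\in L^\infty(d\theta)$ complex-valued. Let $\Sigma=\{z\ne0\mid|\arg z|<1\text{ or }|\arg(-z)|<1\}$. There are absolute constants $c_0,C>0$ with the following property. If $\varphi$ is bounded on $\Sigma\cup\{0\}$ and holomorphic on $\Sigma$, then $\varphi(D_\beta)$ depends holomorphically on $\beta$ for $\|\beta\|_\infty<c_0$, and
\[
 \|\varphi(D_\beta)\|\le C\sup|\varphi|.
\]
(Their theorem concerns $d+B^{-1}d^*B$ on a compact manifold. On the circle, take $B=e^\beta$ on functions and $B=e^{-\beta}$ on $1$-forms. This operator then acts on $f\pm ie^\beta f\,d\theta$ by $f\mapsto\pm D_\beta f$.)

Let $\Pi_+,\Pi_-,\Pi_0$ be the spectral projections of $D$ onto $(0,\infty)$, $(-\infty,0)$ and $\{0\}$. Consider the family of operators $\mathcal U$ consisting of $\Pi_0$ and of $\Pi_\pm|D|^{i\tau}$ for $\tau\in\mathbb R$. We put a measure $\nu$ on this family. It gives mass $1$ to $\Pi_0$, and equals $2\tau\,d\tau/\sinh(\pi\tau)$ for each of the two signs. Recall that
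\begin{equation}
 \int_{\mathbb R}x^{i\tau}\,\frac{2\tau\,d\tau}{\sinh\pi\tau}=\frac{4x}{(1+x)^2}\qquad(x>0).\tag{22}
\end{equation}
In particular, $\int\mathcal U\mathcal U^*d\nu=1$.

Fix $r_*$, and choose $\theta$ proportional to arc length on $S(r_*)$. This change of coordinate acts on our operators by a unitary conjugation independent of $r$. Now $F=F_*e^{\beta}$, where $F_*$ is constant, $\beta(r_*,\cdot)=0$ and $\beta'=h$. Hence
\[
 \varphi(D)=e^{\beta/2}\,\varphi(D_\beta/F_*)\,e^{-\beta/2}.
\]
The function $\varphi$ defining $\mathcal U$ is bounded by $e^{|\tau|}$ on $\Sigma\cup\{0\}$, with $\tau=0$ in the case of $\Pi_0$. This bound is unchanged by dilation. So Cauchy's estimates give, at $r=r_*$,
\[
 \|\mathcal U'\|\le Ce^{|\tau|}\|h\|_\infty,\qquad
 \|\mathcal U''\|\le Ce^{|\tau|}(\|h\|_\infty^2+\|h'\|_\infty),
\]
with an absolute constant $C$. Define
\[
 \Gamma=\int\mathcal U\,(\mathcal U^*)'\,d\nu.
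\]
Since $\|\mathcal U\|\le1$ and $e^{2|\tau|}$ is $\nu$-integrable, (20) holds. Differentiating $\int\mathcal U\mathcal U^*d\nu=1$ shows that $\Gamma^*=-\Gamma$.

Let $e_j$, $j\in\mathbb Z$, be the normalized eigenfunctions of $D$, with eigenvalues $d_j=2\pi j/\operatorname{length}S(r)$. They are the Fourier modes in arc length, multiplied by $F^{1/2}$. The coefficients of $v=\sum v_je_j$ and their $r$-derivatives decrease rapidly, which justifies the following calculation. Since $\mathcal U$ commutes with $D$, we have $\|Dv\|^2=\int\langle D^2\mathcal U^*v,\mathcal U^*v\rangle d\nu$. Therefore
\[
 \frac d{dr}\|Dv\|^2=2\re\langle D^2v,v'+\Gamma v\rangle+\int\langle(D^2)'\mathcal U^*v,\mathcal U^*v\rangle\,d\nu.
\]
The formula for $D'$ gives $\langle(D^2)'e_j,e_k\rangle=-\frac12(d_j+d_k)^2\langle he_j,e_k\rangle$. By (22), the last integral is
\[
 -2\sum_{jk>0}d_jd_k\,v_j\bar v_k\,\langle he_j,e_k\rangle
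 =-2\sum_\pm\int h\,|D\Pi_\pm v|^2\,d\theta\le-\frac{2a}r\|Dv\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition $5.1$]
Put $v=e^\rho F^{1/2}w$, $\Phi=e^\rho F^{1/2}(\Delta+\lambda)w$ and $q=\lambda+\rho'^2$. Then
\[
 v''+qv-D^2v=\Phi+2\rho'v'+(\rho''+W)v.
\]
Put $y=v'+\Gamma v$, so that $y'=v''+\Gamma y+(\Gamma'-\Gamma^2)v$. Consider
\[
 \mathcal E=\|y\|^2+q\|v\|^2-\|Dv\|^2.
\]
By (21) and the skew-adjointness of $\Gamma$,
\begin{align*}
 \mathcal E'\ge{}&2\re\bigl\langle\Phi+2\rho'(y-\Gamma v)+(\rho''+W+\Gamma'-\Gamma^2)v,\ y\bigr\rangle\\
 &+q'\|v\|^2+\frac{2a}r\|Dv\|^2.
\end{align*}
By (15) and (20), the terms of the inner product containing $\rho'$ and $\rho''$ contribute at least
\[
 -\rho'(\|\Gamma\|+2/r)^2\|v\|^2\ge-o(1/r)\,q\|v\|^2.
\]
Moreover, $\|W+\Gamma'-\Gamma^2\|=o(1/r)$, $rq'\ge-\gamma q/2$ and $\gamma\le2a$. Hence
\[
 (r^\gamma\mathcal E)'\ge\frac\gamma4\,r^{\gamma-1}(\|y\|^2+q\|v\|^2)-2r^\gamma\|\Phi\|\,\|y\|
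\]
for $r\ge s_0$, where $s_0$ does not depend on $\rho$. Integration in $r$ and the Schwarz inequality give (19).
\end{proof}

\section{Vanishing near infinity}

Condition (15) admits bounded weights which are arbitrarily steep on a given interval. We can therefore prove vanishing directly, without first establishing polynomial or exponential decay.

Let $\chi_0=\chi_0(s)$ be a smooth function which is $0$ for $s\le s_0$ and $1$ for $s\ge s_0+1$. Let $\phi_R=\phi(r/R)$, where $\phi$ is smooth, equal to $1$ on $[0,5/4]$ and to $0$ on $[7/4,\infty)$. Since $\Delta r$ is bounded, $|\nabla\phi_R|+|\Delta\phi_R|\le C/R$. For a solution of $\Delta u+\lambda u=0$, Caccioppoli's inequality gives
\begin{equation}
 \int_{B(5R/4,\,7R/4)}(|\nabla u|^2+|u|^2)\le C\int_{B(R,2R)}|u|^2.\tag{23}
\end{equation}

\begin{prop}
Let $E$ be as in Theorem $1.1$, and let $\Delta u+\lambda u=0$ on $B(r_0,\infty)$, with $\lambda>0$. If
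\[
 \liminf_{R\to\infty}R^{\gamma-1}\int_{B(R,2R)}|u|^2=0
\]
for some $\gamma>0$, then $u\equiv0$.
\end{prop}

\begin{proof}
We may assume $\gamma\le a$. Under $(*_3)$, let $s=r$. For $k,\Lambda\ge1$, define $\rho$ by
\[
 \rho'(s)=k\,s^{-\gamma/4}(1+s/\Lambda)^{-2},\qquad\rho(s_0+1)=0.
\]
This function is bounded, and $-s\rho''/\rho'=\gamma/4+2s/(\Lambda+s)\in(0,3)$. Furthermore,
\[
 -4s\rho'\rho''=\gamma\rho'^2+\frac{8s\rho'^2}{\Lambda+s}\le\gamma\rho'^2+8k^2\Lambda^{-\gamma/2}.
\]
For each $k$, choose $\Lambda\ge s_0+2$ with $8k^2\Lambda^{-\gamma/2}\le\gamma\lambda$. Then (15) holds with $\mu=\gamma$.

Apply (19) to $w=\chi_0\phi_Ru$. By (23), the derivatives of $\phi_R$ contribute at most
\[
 Ce^{2\sup\rho}R^{\gamma-1}\int_{B(R,2R)}|u|^2
\]
to the right side. This tends to $0$ along a sequence $R\to\infty$. The derivatives of $\chi_0$ are supported where $\rho\le0$, so their contribution is bounded independently of $k$. On $\{s\ge s_0+2\}$ we have $\rho\ge c_1k$, with $c_1>0$ independent of $k$. Thus
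\[
 e^{2c_1k}\int_{\{s\ge s_0+2\}}s^{\gamma-1}|u|^2\le C
\]
for all $k$, and $u$ vanishes for $s\ge s_0+2$. Since $B(r_0,\infty)$ is connected, unique continuation gives $u\equiv0$.
\end{proof}

Theorem 1.1 follows by applying Proposition 6.1 with $\gamma/2$ in place of $\gamma$.

\begin{proof}[Proof of Theorem $1.2$]
Lemma 2.1 shows that $\Delta r\to0$ on $E$. By \cite{K0}, this implies that the essential spectrum is $[0,\infty)$. An $L^2$ eigenfunction with $\lambda>0$ vanishes on $B(r_0,\infty)$, by (1) with $\gamma=1$. Hence it vanishes on $M$. An $L^2$ harmonic function on a complete manifold is constant. It is zero here, because $(*_1)$ forces infinite volume.
\end{proof}

\section{Absolute continuity}

We now prove Theorem 1.3. Fix $0<\gamma\le\min\{a,\delta/8\}$. For $\Lambda\ge1$, define $\Theta_\Lambda$ by
\[
 s\Theta_\Lambda'/\Theta_\Lambda=\mu=\gamma(1+s/\Lambda)^{-\gamma},\qquad\Theta_\Lambda(1)=1.
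\]
Then (14) holds and $\mu\ge\gamma(2s)^{-\gamma}$. Since $\eta=O(s^{-\delta/4})$, Proposition 4.1 applies with $\rho=0$ and with $s_0$ independent of $\Lambda$. Each $\Theta_\Lambda$ is bounded, and
\[
 \Theta_\Lambda\le s^\gamma,\qquad\Theta_1'\ge\frac\gamma2\,s^{-1-\gamma},\qquad
 \lim_{\Lambda\to\infty}\Theta_\Lambda'=\gamma s^{\gamma-1}.
\]
By Fatou's lemma and Proposition 6.1, a solution of $\Delta u+\lambda u=0$ on $B(r_0,\infty)$ with $\lambda>0$ therefore satisfies
\begin{equation}
 \sup_{\Lambda\ge1}\int\Theta_\Lambda'\,|\chi_0u|^2<\infty\quad\Longrightarrow\quad u\equiv0.\tag{24}
\end{equation}

\begin{proof}[Proof of Theorem $1.3$ {\rm(i)}]
Suppose that the lower limit is $0$. Apply (16) to $\chi_0\phi_Ru$, with $\Theta=\Theta_\Lambda$. By (23), the derivatives of $\phi_R$ contribute at most $C(\sup\Theta_\Lambda)R^{-1}\int_{B(R,2R)}|u|^2$. This tends to $0$ along a sequence. The contribution of the derivatives of $\chi_0$ is bounded independently of $\Lambda$. So (24) gives $u\equiv0$, a contradiction.
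\end{proof}

\begin{proof}[Proof of Theorem $1.3$ {\rm(ii)}]
We use the classical compactness argument for limiting absorption. Since $\gamma$ can be taken arbitrarily small, we may assume $\ell=(1+\gamma)/2$. Let $\|\cdot\|$ be the norm of $L^2(M)$, and put $\|f\|_\pm=\|(1+r)^{\pm\ell}f\|$.

If (2) fails, there are $w_k$ in the domain of $\Delta$, numbers $\lambda_k\to\lambda$ in $I$, and $0<|\varepsilon_k|\le1$, such that
\[
 \|w_k\|_-=1,\qquad f_k=(\Delta+\lambda_k+i\varepsilon_k)w_k,\qquad\|f_k\|_+\to0.
\]
The imaginary and real parts of $\int f_k\bar w_k$ give
\[
 |\varepsilon_k|\,\|w_k\|^2\le\|f_k\|_+,\qquad\|\nabla w_k\|^2\le\lambda_k\|w_k\|^2+\|f_k\|_+.
\]
Hence $\varepsilon_k\to0$ and $|\varepsilon_k|\,\|w_k\|_{H^1}^2\to0$. Testing the equation with $(1+r)^{-2\ell}\bar w_k$ shows that $\|\nabla w_k\|_-$ is bounded. By elliptic regularity, a subsequence converges in $H^1_{\rm loc}$ to a solution of $\Delta u+\lambda u=0$ on $M$.

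Since $\Theta_\Lambda$ is bounded, (16) extends to $\chi_0w_k$, by cutting off with $\phi_R$ and mollifying. We have
\[
 (\Delta+\lambda_k)(\chi_0w_k)=\chi_0f_k-i\varepsilon_k\chi_0w_k+[\Delta,\chi_0]w_k.
\]
Put $\Omega=\{s_0\le s\le s_0+1\}$. For each fixed $\Lambda$, we obtain
\begin{equation}
 \limsup_{k\to\infty}\int\Theta_\Lambda'\,|\chi_0w_k|^2\le C\int_\Omega(|\nabla u|^2+|u|^2),\tag{25}
\end{equation}
where $C$ does not depend on $\Lambda$. Fatou's lemma and (24) show that $u$ vanishes on $B(r_0,\infty)$, and so on $M$. Now use (25) with $\Lambda=1$. Since $w_k\to0$ in $L^2_{\rm loc}$ and $\overline U$ is compact, we get $\|w_k\|_-\to0$. This contradiction proves (2).

By (2) and Stone's formula, the spectral measure of every $f\in C_0^\infty(M)$ is absolutely continuous on $(0,\infty)$. It has no atom at $0$, by Theorem 1.2. Since these $f$ are dense, the spectrum is purely absolutely continuous.
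\end{proof}

\section{An example with an eigenvalue}

We prove Theorem 1.5. Like the examples in \cite{K1,JL}, ours is of Wigner--von Neumann type. To keep the curvature negative, we add the oscillation to a metric whose curvature is asymptotic to $-9/r$.

By scaling, we may assume $\lambda=1$. Consider $g=dr^2+F(r)^2g_{S^{n-1}}$ on $\mathbb R^n$, and put $h=F'/F$ and $H=(n-1)h$. All sectional curvatures lie between $-(h'+h^2)$ and $(1-F'^2)/F^2$. Let $u$ be the radial solution of $\Delta u+u=0$ which is smooth at the origin, with $u(0)=1$. Define its phase $\theta$ by $(u,u')=(u^2+u'^2)^{1/2}(\cos\theta,-\sin\theta)$, and put $\mathcal W=F^{n-1}(u^2+u'^2)$. Then
\begin{equation}
 \theta'=1-\tfrac12H\sin2\theta,\qquad(\log\mathcal W)'=H\cos2\theta.\tag{26}
\end{equation}

Choose a smooth $F_0$, with $F_0''>0$ on $(0,\infty)$, which equals $\sinh r$ on $[0,1]$ and $e^{6\sqrt r}$ on some $[r_1,\infty)$. This is possible for large $r_1$, since the slope of the chord over $[1,r_1]$ then lies strictly between the two end slopes. Let $r_2>r_1$ be large. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $F=F_0$ for $r\le r_2$. For $r\ge r_2$, put
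\[
 h=\frac3{\sqrt r}-\frac{4\chi(r/r_2)\cos2\theta}{(n-1)r}.
\]
Here $\theta$ solves the first equation of (26) with this expression for $h$, starting from the phase already determined at $r_2$. The right side of that equation is smooth and bounded, so the solution exists for all $r\ge r_2$. This defines a smooth $F$. By uniqueness, $\theta$ is the phase of $u$.

For $r\ge r_2$, we have $\theta'=1+O(r^{-1/2})$ and
\[
 h'+h^2=\frac1r\Bigl(9+\frac{8\chi(r/r_2)\sin2\theta}{n-1}\Bigr)+O(r^{-3/2}),
\]
uniformly in $r_2$. If $r_2$ is large, this lies between $1/(2r)$ and $18/r$. Thus $F''>0$ and $F'>1$ on $(0,\infty)$, and $-h^2<(1-F'^2)/F^2<0$. It follows that $-C/(1+r)\le K<0$.

Put $H_0=3(n-1)/\sqrt r$. For $r\ge2r_2$, repeated use of $1=\theta'+\frac12H\sin2\theta$ gives
\[
 H\cos2\theta=-\frac2r+\Bigl(H_0\cos2\theta+\frac{H_0^2}4\sin4\theta-\frac2r\cos4\theta\Bigr)\theta'+O(r^{-3/2}).
\]
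The terms containing $\theta'$ have bounded integrals, by integration by parts. Hence $\mathcal W=O(r^{-2})$, and $u\in L^2(M)$. This proves Theorem 1.5.

\section{Remarks}

Some expansion hypothesis such as $(*_1)$ is necessary. Take a surface of revolution which is a cylinder of radius $1$ near infinity and contains a long cylinder of radius $2$. On the first angular mode, the essential spectrum begins at $1$, while a test function on the wide part has Rayleigh quotient close to $1/4$. So there is an embedded eigenvalue, although $K$ has compact support.

The logarithm in $(*_2)$ is the number of dyadic scales in Section 3. Each scale costs $O(L^{-2})$ in the lower bound for $\nabla^2s$, and the same amount in the bound for $\Delta G$. Whether $K=o(1/r)$ suffices on Cartan--Hadamard manifolds of dimension $n\ge3$ is not decided here.

\end{document}
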